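\documentclass[fontsize=10]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{choice}{Choice}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\br}{\bar\rho}

\begin{document}
\title{Density of finite-time singularities for the unforced 2D Boussinesq equation and blow-up near Rayleigh--Taylor unstable equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

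\begin{abstract}
We prove that the smooth finite-energy data which blow up in finite time under the unforced inviscid 2D Boussinesq equation are dense in $H^\infty(\R^2)$. We also prove that every non-constant monotone stratification with the heavy fluid on top is an $H^\infty$ limit of fluids at rest which blow up. The singularity can be placed near any point where the stratification is strict. It forms at a single point, and the solution remains H\"older continuous with every exponent below one. The mechanism is a cascade of layers, each of which sheds its vorticity just before it turns horizontal.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Physical model}

We consider the inviscid incompressible Boussinesq system on $\R^2$ with no external force,
\begin{equation}\label{eq:B}
\partial_tu+u\cdot\nabla u=-\nabla p+\rho e_2,\qquad \partial_t\rho+u\cdot\nabla\rho=0,\qquad\nabla\cdot u=0.
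\end{equation}
Here $u$ is the velocity, $p$ is the pressure and $\rho$ is the buoyancy, that is, minus the density fluctuation. Up to a rotation and the sign of $\rho$, this is the system of \cite{CLM} with both forces set to zero. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ obeys $\partial_t\omega+u\cdot\nabla\omega=\partial_1\rho$.

Every pair $(0,\br(x_2))$ is an equilibrium. Where $\br'<0$, heavy fluid lies above light fluid, which is the Rayleigh--Taylor unstable configuration. We always assume that $\br$ is smooth and that its derivatives of order at least one are bounded. We work in
\[
\X=\{(u,\rho):\ u\in H^\infty(\R^2),\ \nabla\cdot u=0,\ \rho-\br\in H^\infty(\R^2)\},\qquad H^\infty=\textstyle\bigcap_sH^s .
\]
The choice $\br=0$ gives the usual finite-energy setting. A datum \emph{blows up} if its maximal time of existence in $\X$ is finite.

\subsection{Context}

Local existence and a continuation criterion for \eqref{eq:B} go back to Chae and Nam \cite{CN} (1997). Chen and Hou \cite{CH} (2022) proved blow-up from smooth data in the presence of a boundary. Elgindi and Pasqualotto \cite{EP} (2023) proved it in the plane from $C^{1,\alpha}$ data.

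Layer cascades were developed for forced equations by C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2} (2023--2024). C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM} (2025) applied them to the Boussinesq system and obtained a singularity with forces in $C^{1,\alpha}$, $\alpha<\sqrt{4/3}-1$. Alp\"oge and Buckmaster \cite{AB} (2026) made the forces smooth.

The force was removed for the 3D Euler equations by OpenAI \cite{OA} (2026); see the exposition \cite{Z1}. Zheng \cite{Z2} and Dai \cite{Dai} then removed it for the porous media equation. For \eqref{eq:B}, Chen, Hou and Xiang \cite{CHX} (2026) constructed smooth blow-up solutions on $\T^2$. The strongest result known to us is due to Shao, Wei and Zhang and is stated in \cite[Theorem 1.4]{SWZ} (2026). It says that for any divergence-free $u_0\in H^\infty(\R^2)$ there is $\rho_0\in C_c^\infty$, arbitrarily small in $L^\infty$, such that $(u_0,\rho_0)$ blows up in an arbitrarily short time. We know these last two works only through the account in \cite{SWZ}.

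So smooth singularities exist, and one can ask how widespread they are. A short lifespan forces the perturbation to be large in smooth norms. Thus the theorem just quoted does not decide whether some global solution has a smooth neighborhood of global solutions. Nor does it decide whether the Rayleigh--Taylor instability, whose nonlinear growth is classical \cite{HG}, can lead from an arbitrarily small smooth disturbance to a singularity. We answer the first question in the plane, and the second for monotone stratifications. A density theorem of a different kind, for the forces in the Navier--Stokes equations, is proved in \cite{CCN}.

\subsection{Main result}

\begin{thm}\label{thm:dense}
Assume that for every $L>0$ there is an interval of length $L$ on which $\br'\le1/L$. This holds if $\br=0$, if $\br'\le0$, and if $\br'\to0$ at $+\infty$ or at $-\infty$. Then for every $(u_0,\rho_0)\in\X$, $s\in\mathbb N$ and $\varepsilon>0$ there is a datum $(\tilde u_0,\tilde\rho_0)\in\X$ which blows up under \eqref{eq:B} and satisfies
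\[
\|\tilde u_0-u_0\|_{H^s}+\|\tilde\rho_0-\rho_0\|_{H^s}<\varepsilon .
\]
\end{thm}

\begin{thm}\label{thm:RT}
Assume $\br'\le0$, and let $x^0\in\R^2$ satisfy $\br'(x^0_2)<0$. For every $s\in\mathbb N$ and $\varepsilon>0$ there is an area-preserving diffeomorphism $\Phi$, with $\Phi-\id\in H^\infty$ and $\|\Phi-\id\|_{H^s}<\varepsilon$, such that the datum $(0,\br\circ\Phi)$ blows up. If $T_*$ denotes its lifespan, then:
\begin{enumerate}
\item There is a particle trajectory $x(t)$, tending as $t\to T_*$ to a point $x_*$ with $|x_*-x^0|<\varepsilon$, along which $\partial_2\rho\to-\infty$. Moreover $\int_0^{T_*}\|\nabla\rho\|_{L^\infty}dt=\infty$.
\item $u$ and $\rho-\br$ are bounded in $C^\gamma(\R^2)$ on $[0,T_*)$ for every $\gamma<1$.
\item Outside any neighborhood of $x_*$, each spatial derivative of $u$ and $\rho-\br$ is bounded on $[0,T_*)$.
\end{enumerate}
\end{thm}

\begin{rem}
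By Theorem \ref{thm:dense}, the set of data with a global smooth solution has empty interior in $\X$. In particular, no smooth finite-energy solution is globally stable in any Sobolev norm, however high.
\end{rem}

\begin{rem}[What is not proved]
We do not show that the singularities are stable. In Theorem \ref{thm:dense} the singularity that we add lies far from the bulk of the given datum, and the argument does not give density on $\T^2$. In Theorem \ref{thm:RT} we need $\br'\le0$ everywhere, although it is natural to expect that $\br'(x_2^0)<0$ suffices. Neither theorem covers the uniformly stable profile $\br=x_2$.
\end{rem}

\subsection{Ideas behind the blow-up}

This subsection is informal. We build a sequence of exact flow maps. Each is obtained from the preceding one by a localized, rapidly oscillating shear of the particle labels, called a \emph{layer}. The error made by a layer is removed by a correction which vanishes at the final time $T$. This boundary value problem in time is well conditioned when the pressure Hessian is bounded \emph{above} by a small multiple of $T^{-2}$.

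A new layer can grow exponentially only if the preceding one has almost no shear. We therefore look for a state in which the vorticity of a strong layer vanishes just before that layer turns horizontal. Such a state reproduces itself on a shorter time scale once one amplitude is tuned.

If $\br'\le0$, the pressure Hessian of the equilibrium is non-positive, so $T$ can be as long as we like. This gives the instability time to amplify extremely small seeds. Three seeds are enough to reach the self-reproducing state, and this proves Theorem \ref{thm:RT}.

For Theorem \ref{thm:dense}, we place a small blow-up solution far from the given one. The interaction is weak, but it destroys the tuning of all late layers. We cannot rebuild them from time zero, because the given solution need not obey the Hessian bound. We rebuild them on a short final interval, chosen to begin when the strain is unusually small, and then solve backward in time.

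\subsection{Differences and similarities with other blow-ups}

Several ingredients come from earlier work. The cascade is due to \cite{CM1,CM2,CLM}. Amplifying a wave by the Rayleigh--Taylor instability and then bringing its vorticity back to zero appears in \cite{AB}. Doing so without a force, by means of an inclined shear, is the idea of \cite{CHX}, and Section \ref{sec:time} is a variant of it.

From \cite{OA} we take the use of exact solutions at every stage, the independent phase variable, the boundary value problem in time, and the asymmetric profile which preserves the one-sided Hessian bound. The link between that bound and minimality of the action is due to Brenier \cite{Br}. A Lagrangian problem with free initial position and fixed final position is used in \cite{SWZ}. That the Lagrangian equations lose no derivatives goes back to \cite{EM}.

The new steps are the long-time start from an equilibrium and the rebuilding of a cascade inside another solution. Both need a quantitative form of the cascade, which we prove in full. Our proof uses no high-order expansions and no Gevrey estimates. We first solve the nonlinear problem by a contraction, and afterwards show that the oscillating part of the solution is negligible at early times.

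\subsection{Section overview}

Section \ref{sec:constr} sets up the Lagrangian equations and their linearization. Section \ref{sec:layer} adds one layer to an exact solution. Section \ref{sec:time} studies the dynamics at one particle and runs the cascade. Section \ref{sec:close} proves the two theorems.

\subsection{Functional spaces and notation}

We write $x^\perp=(-x_2,x_1)$, $x\times y=x_1y_2-x_2y_1$, $\{f,g\}=\nabla f\times\nabla g$, $(x\otimes y)z=(y\cdot z)x$ and $(\nabla X)_{ij}=\partial_jX_i$. The symbol $C^kH^s$ stands for $C^k([0,T];H^s)$. Constants $C$ and $C_s$ may change from line to line. They depend on $\br$ only through bounds for $\br'$ and its derivatives.

With $\varrho=\rho-\br$ and the Leray projector $\PP$, system \eqref{eq:B} reads
\begin{equation}\label{eq:pert}
\partial_tu+\PP(u\cdot\nabla u)=\PP(\varrho e_2),\qquad\partial_t\varrho+u\cdot\nabla\varrho+\br'u_2=0 .
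\end{equation}
The standard energy method (as in \cite[Chapter 3]{MB}) gives local well-posedness in $\X$ in both time directions, and the following stability property.
\begin{itemize}
\item[(S)] Let $s\ge3$. Suppose a pair is bounded by $M$ in $H^{s+1}$ on $[0,T]$ and solves \eqref{eq:pert} up to an error of size $\epsilon$ in $H^s$, where $\epsilon$ is small in terms of $s,M,T$. Then any datum in $\X$ which is $\epsilon$-close to it in $H^s$ at one time generates a solution in $\X$ on $[0,T]$. This solution stays $C(s,M,T)\epsilon$-close to it in $H^s$.
\end{itemize}

\section{Construction}\label{sec:constr}

\subsection{The Lagrangian equations}

Fix a \emph{reference datum} $(u_0,\rho_0)\in\X$ with vorticity $\omega_0$, and put $g=\nabla\rho_0$. A \emph{Lagrangian solution} on $[0,T]$ is a map $X(t,a)$ with $X-\id\in C^2H^\infty$ which satisfies Cauchy's form of the equations,
\begin{equation}\label{eq:cauchy}
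\{X_1,X_2\}=1,\qquad\sum_{i}\{\partial_tX_i,X_i\}=\omega_0+\int_0^t\{\rho_0,X_2\}\,dt'.
\end{equation}
Each $X(t)$ is a proper local diffeomorphism of $\R^2$, hence a diffeomorphism. Set $u=\partial_tX\circ X^{-1}$ and $\rho=\rho_0\circ X^{-1}$. The sum in \eqref{eq:cauchy} equals $\omega\circ X$, and $\{\rho_0,X_2\}=\partial_1\rho\circ X$. So $(u,\rho)$ solves \eqref{eq:B}; this uses only one time derivative of $X$. Conversely, the flow of a solution of \eqref{eq:B} is a Lagrangian solution.

We do not require $X(0)=\id$. The initial vorticity and buoyancy are $\omega_0\circ X(0)^{-1}$ and $\rho_0\circ X(0)^{-1}$. In particular $u(0)=0$ if $u_0=0$. We set
\begin{gather*}
|X|_s=1+\|X-\id\|_{C^2H^s}+\|u_0\|_{H^s}+\|\rho_0-\br\|_{H^s},\\
F=\nabla X,\qquad H=-(F''-e_2\otimes g)F^{-1},
\end{gather*}
where primes are time derivatives. For a solution, $F'F^{-1}=\nabla u\circ X$ and $H=\nabla^2p\circ X$.

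For any fields $F,g$ with $\det F=1$, let $\K$ be the least $k\ge0$ such that, at every point and for every unit vector $e$,
\[
e\cdot He\le k/T^2\ \text{ on }[0,T],\qquad e\cdot F'F^{-1}e\ge-k/T\ \text{ at }t=0 .
\]
Shortening the time interval does not increase $\K$.

\subsection{The layer equations}

In this subsection the label is fixed. For a curve $\xi(t)\in\R^2$, put
\[
\W\xi=F^T\xi'-F'^T\xi+g\int_0^t\xi_2\,dt'.
\]
For a vector $\eta\ne0$, put $w=F\eta$. The \emph{amplitude equation} is $\eta\cdot\W(yw)=0$, that is,
\begin{equation}\label{eq:amp}
|w|^2y'+(g\cdot\eta)\int_0^tw_2y\,dt'=0 .
\end{equation}
Its solutions form a one-dimensional space, and they satisfy $y'(0)=0$.

\begin{lem}\label{lem:ode}
Assume $\K\le1/8$.
\begin{enumerate}
\item If $t_1\le T$ and $\xi(t_1)=0$, then $\int_0^{t_1}\W\xi\cdot(F^{-1}\xi)'\,dt\ge\frac34\int_0^{t_1}|\xi'|^2dt$.
\item A non-zero solution of \eqref{eq:amp} never vanishes. The function $z=|w||y|$ satisfies $z(t)\le2z(t')$ for $t\le t'$, and
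\begin{equation}\label{eq:V}
z''=\V z,\qquad\V=\frac{|w|''}{|w|}-\frac{(g\cdot\eta)w_2}{|w|^2}.
\end{equation}
\item If $\V\ge\Gamma^2/2$ on $[t_-,t_+]$ and $\Gamma(t_+-t_-)\ge8$, then $z'/z\ge\Gamma/2$ on $[t_-+4/\Gamma,t_+]$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $S=F'F^{-1}$. The first two terms of $\W\xi$ contribute
\[
(\xi'-S^T\xi)\cdot(\xi'-S\xi)=|\xi'|^2-(\xi\cdot S\xi)'+\xi\cdot F''F^{-1}\xi .
\]
After we integrate the third term by parts, the integral equals $\int(|\xi'|^2-\xi\cdot H\xi)\,dt+\xi\cdot S\xi|_{t=0}$. Now use $|\xi(t)|^2\le T\int|\xi'|^2$.

2. Differentiating \eqref{eq:amp} gives \eqref{eq:V} as long as $y\neq0$. Since $w''=-Hw+(g\cdot\eta)e_2$, we have
\[
\V=\frac{(w\times w')^2}{|w|^4}-\frac{w\cdot Hw}{|w|^2}\ge-\frac1{8T^2}.
\]
The function $q=z'/z$ solves $q'=\V-q^2$, and $q(0)=(|w|'/|w|)(0)\ge-1/(8T)$. By comparison, $q\ge-1/(2T)$ on $[0,T]$. This gives both claims.

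3. We have $q(t_-)\ge-\Gamma/16$, and $q'\ge\Gamma^2/4$ whenever $|q|\le\Gamma/2$.
\end{proof}

Each Lagrangian solution will carry a marked label, its \emph{center}. We write it as $a=0$; for another center $a_*$, replace $a$ by $a-a_*$ in the definition of the layers. At the center we put
\[
v=Fg^\perp=(-\partial_2\rho,\partial_1\rho),
\]
and we normalize $\eta$ by $g\cdot\eta=-1$. Then, along the central trajectory,
\begin{equation}\label{eq:center}
v\times w=1,\qquad\omega=v'\cdot w-v\cdot w',\qquad\omega'=v_2,\qquad(|w|^2y')'=w_2y .
\end{equation}
Put $\zeta=-\eta^\perp$, so that $\zeta\cdot\eta=0$, $\zeta\cdot g^\perp=1$ and $\zeta^\perp=\eta$. Define
\[
\Pi=yw_1-2y'\,w\times w'.
\]

\begin{lem}\label{lem:alg}
For $\mu\in\R$, let $F_\mu=F(I+\mu y\,\eta\otimes\zeta)$, and let $H_\mu$ be the corresponding matrix $H$. Then $F_\mu g^\perp=v+\mu yw$, and
\[
F_\mu'F_\mu^{-1}=F'F^{-1}-\mu y'\,w\otimes w^\perp,\qquad H_\mu=H-\mu\Pi\,\frac{w^\perp\otimes w^\perp}{|w|^2}.
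\]
In particular, the vorticity of $F_\mu$ is $\omega+\mu|w|^2y'$.
\end{lem}

\begin{proof}
The first two formulas follow from $\zeta\cdot\eta=0$ and $F^{-T}\zeta=-w^\perp$. Since $F_\mu\eta=w$, we have $H_\mu w=Hw$. Applying $H_\mu F_\mu$ to $g^\perp$ gives
\[
(H_\mu-H)v=-\mu\big[(yw)''+yHw\big]=-\mu\big[y''w+2y'w'-ye_2\big].
\]
By \eqref{eq:center}, the last bracket is orthogonal to $w$. Its scalar product with $w^\perp$ is $-\Pi$. Finally, $v\cdot w^\perp=-1$.
\end{proof}

\subsection{The linearized problem}

We use a slow variable $b\in\R^2$ and a phase $\theta\in\T$. Let
\[
d=\kappa\nabla_b+\zeta\partial_\theta,\qquad0<\kappa\le1 .
\]
Now $\PP$ denotes the orthogonal projection in $L^2(\R^2\times\T)$ onto the fields with $d\cdot\xi=0$. It is a Fourier multiplier, and the symbol of $d$ vanishes only on a null set. So $\PP\xi=0$ if and only if $d\times\xi=0$. The usual operators on the plane correspond to $\kappa=1$, $\zeta=0$ and functions independent of $\theta$.

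Let $E$ be the space with norm $\|\xi\|_{H^2}+\|d\xi\|_{H^2}$. Then
\begin{equation}\label{eq:bil}
\big\|\PP[(d\xi)^T\tilde\xi]\big\|_E+\big\|(I-\PP)[\xi_1\,d^\perp\tilde\xi_2]\big\|_E\le C\|\xi\|_E\|\tilde\xi\|_E .
\end{equation}
Indeed, $H^2(\R^2\times\T)$ is an algebra, $d\PP f$ is controlled by $d\times f$, and $d(I-\PP)f$ is controlled by $d\cdot f$. For the two brackets in \eqref{eq:bil}, these expressions are sums of terms $\pm d\xi_i\times d\tilde\xi_j$.

\begin{lem}\label{lem:lin}
Let $F(t,b,\theta)$ and $g(b)$ be $C^2$ in time with values in $C_b^\infty$, with $\det F=1$ and $\K\le1/8$. Let $\Lambda\ge2$ bound $T$, $|\zeta|$, and the derivatives of $F$ and $g$ of order at most $2$ in $t$ and at most $3$ in $(b,\theta)$. Then
\[
\mathcal L\xi=\big(\PP\W\xi,\ (I-\PP)F^{-1}\xi,\ \PP F^{-1}\xi|_{t=T}\big)
\]
is an isomorphism from $C^2E$ onto $C^1(\PP E)\times C^2((I-\PP)E)\times\PP E$, and $\|\mathcal L^{-1}\|\le\Lambda^C$.
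\end{lem}

\begin{proof}
First replace $E$ by $L^2$. To solve $\mathcal L\xi=(f_1,f_2,f_3)$, subtract $F(f_2+f_3)$ from $\xi$. This reduces the problem to $f_2=f_3=0$, so that $\xi=F\beta$ with $\beta=-\int_t^T\sigma$ and $\sigma\in L^2((0,T);\PP L^2)$. By Lemma \ref{lem:ode}.1, the operator $\sigma\mapsto\PP\W\xi$ is coercive on this space, with constant $\Lambda^{-C}$. The Lax--Milgram theorem gives a unique solution. The equation reads
\[
\PP F^TF\sigma=f_1-\PP\Big[(F^TF'-F'^TF)\beta+g\int_0^t(F\beta)_2\Big],
\]
and $\PP F^TF\PP\ge\Lambda^{-C}$ on $\PP L^2$. So $\sigma$ is continuous in time, and then $C^1$, with polynomial bounds.

A constant vector field $\partial$ on $\R^2\times\T$ commutes with $\PP$. By difference quotients, $\mathcal L\partial\xi=\partial f-(\partial\mathcal L)\xi$ whenever $\partial f$ lies in the data space. Here $\partial\mathcal L$ is obtained by differentiating the coefficients. We apply this successively to at most two coordinate derivatives and at most one component of $d$.
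\end{proof}

The next bound is linear in the top norm. It will prevent a loss of derivatives along the iteration.

\begin{lem}\label{lem:noloss}
Let $Z$ be a Lagrangian solution with $\K\le1/8$. If $s\ge7$ and $\Lambda\ge2+T+|Z|_{s-1}$, then
\[
|Z|_s\le\Lambda^{C_s}\big(1+\|Z(T)-\id\|_{H^s}+\|u_0\|_{H^s}+\|\rho_0-\br\|_{H^s}\big).
\]
\end{lem}

\begin{proof}
Put $x=Z-\id$. The second equation in \eqref{eq:cauchy} is equivalent to
\[
\PP\Big[x'+(\nabla x)^Tx'+g\int_0^tx_2\Big]=u_0+t\,\PP[(\rho_0-\br)e_2].
\]
Apply $\partial^\beta$, with $|\beta|=s-3$, to this identity and to $\det\nabla Z=1$, and put $\xi=\partial^\beta x$. Modulo gradients, $(\nabla\xi)^Tx'=-F'^T\xi$. By the Piola identity, the linear term in the determinant is $\nabla\cdot(F^{-1}\xi)$. So the terms containing $\xi$ form the first two components of $\mathcal L\xi$, on the plane, where $E=H^3$.

The other terms are of three kinds: derivatives of the reference datum, expressions as in \eqref{eq:bil} in $\partial^\gamma x$ and $\partial^{\beta-\gamma}x$ with $0<\gamma<\beta$, and the terms $\PP[\nabla\partial^{\beta-\gamma}\rho_0\int\partial^\gamma x_2]$ with $\gamma<\beta$. By \eqref{eq:bil}, they are bounded by the right side of the claim. So is the third component of $\mathcal L\xi$. Now apply Lemma \ref{lem:lin}.
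\end{proof}

\section{Bounds for one layer}\label{sec:layer}

\begin{choice}
A layer is governed by one large number $N$. We set
\[
P=e^N,\qquad\ell=e^{-N^2},\qquad\lambda=e^{N^3},\qquad\kappa=(\ell\lambda)^{-1}.
\]
The layer has radius $\ell$ and phase $\lambda\zeta\cdot a$. Note that $\kappa\le\ell$ and $\lambda\le\kappa^{-2}$.
\end{choice}

Let $X$ be a Lagrangian solution on $[0,T]$, and let $\eta,w,y$ be as in \eqref{eq:center}. We use the following hypotheses.
\begin{itemize}
\item[(A)] $\K(X)\le1/10$. The numbers $T$, $1/T$, $|X|_{20}$ and $|y(T)|$ are at most $P$, and $|\eta|\le P^2$.
\item[(B)] $\Pi\ge-e^{-N^2}$ on $[0,T]$.
\item[(G)] At the center, $\V\ge\Gamma^2$ on an interval $[t_-,t_+]$ of length at least $\max\{N^4/\Gamma,1/P\}$, for some $\Gamma>0$. We denote its midpoint by $\bar t$.
\end{itemize}
Under (A), Lemma \ref{lem:ode} and \eqref{eq:amp} bound $|\eta|^{\pm1}$, $|w|^{\pm1}$, $\|w\|_{C^2}$ and $\|y\|_{C^2}$ by $P^C$. If (G) also holds, they give
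\begin{equation}\label{eq:tiny}
|y|+|y'|\le P^Ce^{-N^4/4}\quad\text{on }[0,\bar t\,].
\end{equation}

\begin{prop}\label{prop:layer}
Assume (A) and (B), with $N$ large. Then there is a Lagrangian solution $Z$ on $[0,T]$, with the same reference datum, which has the following properties. It depends continuously on $y(T)$ in every $C^2H^s$.
\begin{enumerate}
\item $\K(Z)\le\K(X)+e^{-N}$, and $\|\nabla u_Z(t)\|_{L^\infty}\le\|\nabla u_X(t)\|_{L^\infty}+|w|^2|y'|+e^{-N}$. At the center,
\[
\|\nabla Z-F(I+y\,\eta\otimes\zeta)\|_{C^2}+\|v_Z-v-yw\|_{C^2}+\|\omega_Z-\omega-|w|^2y'\|_{C^0}\le e^{-N}.
\]
\item $\|Z-X\|_{C^1L^\infty}\le e^{-N^3/2}$ and $\|\nabla Z\|_{C^1L^\infty}\le P^C$.
\item If $r\ge20$ and $|X|_{r-1}\le P$, then $|Z|_r\le e^{C_rN^3}|X|_r$.
\item For every $s$ there are $r(s)$ and $N(s)$ such that, if (G) holds, $N\ge N(s)$ and $|X|_{r(s)}\le P$, then
\[
\|Z-X\|_{C^1([0,\bar t];H^s(\R^2))}+\|Z-X\|_{C^1([0,T];H^s(|a|>\ell))}\le e^{-N}.
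\]
\end{enumerate}
\end{prop}

The proof takes up this section. We write $f=O(\epsilon)$ if $\|f\|_{C^2H^s(\R^2\times\T)}\le\epsilon P^{C_s}$ for every $s$ such that $|X|_{s+10}\le P$. By (A), this always includes $s\le10$.

We look for $Z$ in the form
\begin{equation}\label{eq:Z}
Z(t,a)=X(t,a)+\lambda^{-1}\Xi(t,a/\ell,\lambda\zeta\cdot a).
\end{equation}
Regard $F$ and $g$ as functions of $b=a/\ell$. Then $\nabla Z=F+d\Xi$, and \eqref{eq:cauchy} holds if
\begin{equation}\label{eq:lift}
\det(F+d\Xi)=1,\qquad\PP\big[\W\Xi+(d\Xi)^T\Xi'\big]=0\qquad\text{on }[0,T]\times\R^2\times\T .
\end{equation}

\subsection{The approximate solution}

\begin{choice}
Fix $\chi\in C_c^\infty(|b|<1)$ with $0\le\chi\le1$ and $\chi(0)=1$. Let $\delta=P^{-C_1}$, where the constant $C_1$ is so large that $\delta T^2\sup|\Pi|\le P^{-2}$. Put
\[
\varphi(\theta)=2\delta\sum_{k\ge1}(1+2\delta)^{-k}\cos k\theta,
\]
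and let $\varphi_1,\varphi_2$ be its successive primitives of mean zero.
\end{choice}

We have $\varphi\le\varphi(0)=1$, and $\varphi\ge-\delta$ because the Poisson kernel is positive. The derivatives of $\varphi$ are bounded by powers of $P$.

Let $\psi=y(t)\chi(b)\varphi_2(\theta)$. For fixed $t$ and $\theta_0$, let $\Psi$ be the time-one map of the vector field $\lambda^{-2}\nabla_a^\perp[\psi(t,a/\ell,\lambda\zeta\cdot a+\theta_0)]$. It preserves area. It has the form $\Psi(a)=a+\lambda^{-1}\Sigma(t,a/\ell,\lambda\zeta\cdot a+\theta_0)$, where $\Sigma=S(1)$ and
\[
\frac{dS}{d\sigma}=(d^\perp\psi)(t,b+\kappa S,\theta+\zeta\cdot S),\qquad S(0)=0 .
\]
Now $d^\perp\psi=\eta\,\partial_\theta\psi+\kappa\nabla_b^\perp\psi$ and $\zeta\cdot\eta=0$. So both shifts, $\kappa S$ and $\zeta\cdot S$, are transported by a vector field which is $O(\kappa)$. Hence $\Sigma=y\chi\varphi_1\eta+O(\kappa)$.

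Define $\Xi_0$ by $X\circ\Psi=X+\lambda^{-1}\Xi_0$. It is supported in $|b|\le1$, and
\[
\Xi_0=\int_0^1\nabla X\big(t,\ell(b+\sigma\kappa\Sigma)\big)\,d\sigma\ \Sigma=y\chi\varphi_1w+O(\ell).
\]
The matrix $\tilde F=F+d\Xi_0$ has determinant one everywhere, because $\theta_0$ was arbitrary. It equals $F$ for $|b|\ge1$. For $|b|\le1$, it differs by $O(\ell)$ from the matrix $F_\mu$ of Lemma \ref{lem:alg} at the center, with $\mu=\chi\varphi\in[-\delta,1]$.

By (B) and the choice of $\delta$, we have $-\mu\Pi T^2\le2P^{-2}$. Since also $y'(0)=0$, Lemma \ref{lem:alg} gives
\begin{equation}\label{eq:Ktilde}
\K(\tilde F)\le\K(X)+3P^{-2}\le1/8 .
\end{equation}

Consider the residual $\mathcal R=\W\Xi_0+(d\Xi_0)^T\Xi_0'$. By \eqref{eq:amp}, the vector $\W(yw)$ at the center is orthogonal to $\eta$, so it equals $c(t)\zeta$ with $\|c\|_{C^1}\le P^C$. Therefore, with one time derivative fewer in the $O$ symbol,
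\[
\mathcal R=\big[c\chi\varphi_1+(yw)\cdot(yw)'\chi^2\varphi_1\varphi\big]\zeta+O(\ell)
=d\big[c\chi\varphi_2+\tfrac12(yw)\cdot(yw)'\chi^2\varphi_1^2\big]+O(\ell).
\]
Thus $\PP\mathcal R=O(\ell)$.

\subsection{The exact correction}

Put $\Xi=\Xi_0+R$, and let $\mathcal L$ be the operator of Lemma \ref{lem:lin} for $\tilde F$. Modulo $d$-gradients, $(dR)^T\Xi_0'=-(d\Xi_0')^TR$. Also
\[
\det(\tilde F+dR)=1+d\cdot(\tilde F^{-1}R)-d\cdot(R_1d^\perp R_2).
\]
Hence \eqref{eq:lift} follows from
\begin{equation}\label{eq:R}
\mathcal LR=\big(-\PP\mathcal R-\PP[(dR)^TR'],\ (I-\PP)[R_1d^\perp R_2],\ 0\big).
\end{equation}
We have $\|\mathcal L^{-1}\|\le P^C$, the quadratic terms are bounded by \eqref{eq:bil}, and $\ell P^C$ is small. The contraction principle gives a solution with $\|R\|_{C^2E}\le\ell P^C$. It is unique in a ball of radius $P^{-C}$ and depends continuously on $y(T)$. At $t=T$, the last two components of \eqref{eq:R} give $\|R(T)\|_E\le P^C\|R(T)\|_E^2$. So $R(T)=0$.

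If we translate $\tilde F$, $g$ and $\mathcal R$ in $(b,\theta)$, equation \eqref{eq:R} depends smoothly on the translation. By the implicit function theorem and uniqueness, so does the translate of $R$ in $C^2E$. Thus every $\partial^\beta R$ belongs to $C^2E$.

Now differentiate \eqref{eq:R}. The terms $\partial^\beta R$ in the quadratic part are absorbed, because $R$ is small in $C^2E$. Induction on $\beta$ gives
\[
R=O(\ell),\qquad\Xi=O(1).
\]
The same induction bounds every higher norm, locally uniformly in $y(T)$. By interpolation, the continuity in $y(T)$ holds in every $C^2H^s$.

Statements 1 and 2 of Proposition \ref{prop:layer} follow from \eqref{eq:Ktilde}, Lemma \ref{lem:alg} and $R=O(\ell)$, since $\mu=1$ at $(b,\theta)=(0,0)$.

For statement 3, the Sobolev inequality in $\theta$ gives
\begin{equation}\label{eq:restr}
\|f(a/\ell,\lambda\zeta\cdot a)\|_{H^s(\R^2)}\le C_s(\lambda P^2)^s\|f\|_{H^{s+1}(\R^2\times\T)} .
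\end{equation}
So $|Z|_6\le e^{CN^3}$. Since $R(T)=0$, we have $Z(T)=X(T)\circ\Psi$. The map $\Psi-\id$ is supported in the unit ball, and its $C^s$ norm is at most $e^{C_sN^3}$ for every $s$. Hence $\|Z(T)-\id\|_{H^s}\le e^{C_sN^3}|X|_s$. Statement 3 follows by applying Lemma \ref{lem:noloss} for $s=7,\dots,r$ in turn.

\subsection{The oscillating part at early times}

It remains to prove statement 4. Let $U=\partial_\theta\Xi$, and write
\[
F+d\Xi=F^\sharp+U\otimes\zeta,\qquad F^\sharp=F+\kappa\nabla_b\Xi,\qquad w^\sharp=F^\sharp\eta .
\]
Denote the rows of $F^\sharp$ by $F_i^\sharp$. Because $\zeta\times\zeta=0$, the equations \eqref{eq:lift}, the second in curl form, contain no terms quadratic in $U$:
\begin{gather*}
\det F^\sharp+U\times w^\sharp=1,\\
\sum_i(F_i^\sharp)'\times F_i^\sharp+U'\cdot w^\sharp-U\cdot(w^\sharp)'=\omega_0+\int_0^t\big(g\times F_2^\sharp-(g\cdot\eta)U_2\big)dt'.
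\end{gather*}

Fix $b$ and $t_1\le T$. For the moment, let $w=F\eta$ refer to the label $\ell b$. Put $\|f\|_{t_1}=\|f\|_{H^1((0,t_1);L^2(\T))}$. Subtract from each equation its average in $\theta$. We use the Poincar\'e inequality in $\theta$, the identity $\partial_\theta F^\sharp=\kappa\nabla_bU$, and $\Xi=O(1)$. This gives
\[
\|U\times w\|_{t_1}+\|\eta\cdot\W U\|_{L^2((0,t_1)\times\T)}\le\mathcal E,\qquad
\mathcal E:=\kappa P^C\big(\|U\|_{t_1}+\|\nabla_bU\|_{t_1}\big).
\]
So $U=\mathsf yw$ up to an error $P^C\mathcal E$, where the scalar $\mathsf y$ solves \eqref{eq:amp} up to an error $P^C\mathcal E$ in $L^2$. Let $y_b$ be a positive solution of \eqref{eq:amp} at this label, and let $z_b=|w|y_b$. Apply Lemma \ref{lem:ode}.1 to $\xi=\big(\mathsf y-\mathsf y(t_1)y_b/y_b(t_1)\big)w$, and then use Lemma \ref{lem:ode}.2. For $t_2\le t_1$ we obtain
\begin{equation}\label{eq:gain}
\|U\|_{t_2}\le P^C\frac{z_b(t_2)}{z_b(t_1)}\|U(t_1)\|_{L^2(\T)}+P^C\mathcal E .
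\end{equation}

If $|b|>1$, we take $t_1=t_2=T$. The first term vanishes, because $\Xi(T)=\Xi_0(T)$ is supported in $|b|\le1$.

If $|b|\le1$, then $\V$ differs from its central value by at most $\ell P^C$. Since $\Gamma\ge1/P$, it is at least $\Gamma^2/2$ on $[t_-,t_+]$. Put $\hat t_j=t_+-2jN^3/\Gamma$, so that $\hat t_j\ge\bar t$ for $j\le N/4$. By Lemma \ref{lem:ode}.3, $z_b(\hat t_{j+1})\le\lambda^{-1}z_b(\hat t_j)$ for $j+1\le N/4$. Also $\|U(\hat t_j)\|_{L^2(\T)}\le P^C\|U\|_{\hat t_j}$.

Let $D_j=\{(t,b):t<\hat t_j\text{ or }|b|>1\}$, and let $m_j$ be the norm of $(U,U')$ in $L^2(D_j\times\T)$. Integrating the square of \eqref{eq:gain} in $b$ gives
\[
m_{j+1}\le\kappa P^C\big(m_j+\|\nabla_b(U,U')\|_{L^2(D_j\times\T)}\big)\le\kappa P^{C_k}m_j^{1-1/k}.
\]
In the last step we interpolated between $L^2$ and $H^k$ on the time slices of $D_j$, each of which is the plane or the exterior of the unit disc. This step is valid when $|X|_{k+11}\le P$.

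We have $m_0\le P^C\le\kappa^{-1/2}$. Taking $k=2j+2$ at step $j$, induction gives $m_j\le\kappa^{(j-1)/2}$. This holds for each fixed $j$, provided that $N$ is large and $|X|_{2j+11}\le P$.

Now interpolate once more, in $t$ and in $(b,\theta)$, against $\Xi=O(1)$. If $j$, $r(s)$ and $N(s)$ are large enough, then $U$ has size at most $\kappa^{2s+2}$ in $C^1H^{s+1}$, both on $\{t\le\bar t\}$ and on $\{|b|>1\}$. The same bound holds for $\Xi$ minus its average in $\theta$. By \eqref{eq:restr} and its analogue on $\{|a|>\ell\}$, this part contributes at most $\kappa$ to the norms in statement 4. The average in $\theta$ contributes at most $\lambda^{-1}\ell^{-s}P^{C_s}$. Both quantities are much smaller than $e^{-N}$, and Proposition \ref{prop:layer} is proved.\hfill$\square$

\section{Time evolution}\label{sec:time}

\subsection{The toy model}

Let
\[
A(\tau)=\frac{\tau^2}2-\frac{\tau^3}6,\qquad0\le\tau\le1 .
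\]
The function $AA''=\tau^2(3-\tau)(1-\tau)/6$ vanishes at $0$ and $1$. Its derivative is positive on $(0,\bar\tau)$ and negative on $(\bar\tau,1]$, where $\bar\tau=(3-\sqrt3)/2>1/2$. Let $\bar\nu$ be its maximum. For $0<\nu\le\bar\nu$, let $\tau_\nu\in[\bar\tau,1)$ be the solution of $AA''=\nu$.

We use the following compactness property. A solution of $q'=\V-q^2$, with $\V\le M^2$ on $[\tau',1]$, satisfies
\begin{equation}\label{eq:ric}
q(\tau)\le M+\frac1{\tau-\tau'} .
\end{equation}
Suppose that $\V_k$ converges locally uniformly on $(0,1]$, and that the solutions $q_k$ are non-negative on intervals which exhaust $(0,1]$. By \eqref{eq:ric}, a subsequence converges locally uniformly to a non-negative solution of the limiting equation.

\begin{lem}\label{lem:toy}
For $\nu>0$, the equation $q'=\nu/A^2-q^2$ has exactly one non-negative solution $q_\nu$ on $(0,1]$. Put $Q_\nu=A^2q_\nu-AA'$. There are $0<\nu_-<\nu_+<\bar\nu$ such that
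\[
Q_{\nu_-}(\tau_{\nu_-})<0<Q_{\nu_+}(\tau_{\nu_+}).
\]
\end{lem}

\begin{proof}
For existence, take a limit of the solutions with $q_k(1/k)=0$. Any non-negative solution has the form $z'/z$, with $z$ positive, non-decreasing and $z''=\nu z/A^2$. So $z'$ is bounded near $0$. Since $A^{-2}$ is not integrable at $0$, this forces $z(0+)=0$. The Wronskian of two such functions therefore vanishes, which proves uniqueness. By compactness, $q_\nu$ depends continuously on $\nu$.

We have $Q_\nu\,z/A=Az'-A'z$. This quantity tends to $0$ as $\tau\to0$, and its derivative is $(\nu-AA'')z/A$. Hence $Q_{\bar\nu}(\bar\tau)>0$, and any $\nu_+$ close to $\bar\nu$ will do.

As $\nu\to0$, every limit of $q_\nu$ solves $q'=-q^2$, and so is at most $1/\tau$. Also $\tau_\nu\to1$. Hence $\limsup_{\nu\to0}Q_\nu(\tau_\nu)\le A(1)^2-A(1)A'(1)=-1/18$.
\end{proof}

\begin{choice}
We fix $I=[\nu_-,\nu_+]$. To a small angle $\alpha$ we associate $N=\alpha^{-1/40}$ and $P=e^N$.
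\end{choice}

\begin{defn}\label{def:ready}
A family $(X^\nu)_{\nu\in I}$ of Lagrangian solutions on $[0,T]$, with $T=t_0+\Delta$ and $t_0\ge0$, is \emph{$\alpha$-ready} if the following hold.
\begin{enumerate}
\item $\alpha^2\le\Delta\le1$, $T\le P$, $\K(X^\nu)\le1/10-\alpha$ and $|X^\nu|_{20}\le P$.
\item At the center, $F$ (in $C^2[0,T]$) and $g$ depend continuously on $\nu$.
\item Put $\tau=(t-t_0)/\Delta$, $G=(\nu\alpha^2\Delta^2)^{-1}$, $V=\big(v_1/G,\ v_2/(G\alpha)\big)$ and $\varpi=\omega/(G\alpha\Delta)$. As functions of $\tau$,
\begin{equation}\label{eq:model}
\|V-(1,\tau-1)\|_{C^2[0,1]}+\|\varpi-(\tau^2/2-\tau)\|_{C^0[0,1]}\le\alpha^{1/2}.
\end{equation}
\end{enumerate}
The reference datum and the center may depend on $\nu$.
\end{defn}

In words, the center lies in a layer with buoyancy gradient $G$ and a tilt of order $\alpha$. The vorticity is almost zero at time $t_0$, and the layer is almost horizontal at time $T$.

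\subsection{Producing a ready family}

Given $\alpha,\Delta\in(0,1]$, we rescale $w$ as
\begin{equation}\label{eq:W}
W=\Big(\frac{w_1}{\alpha\Delta^2},\ \frac{w_2}{\alpha^2\Delta^2}\Big),\qquad L=(W_1^2+\alpha^2W_2^2)^{1/2}.
\end{equation}
In this subsection and the next, primes denote derivatives with respect to $t/\Delta$, and $\partial_t$ is written out. The amplitude equation gives
\begin{equation}\label{eq:ampW}
(L^2y')'=W_2y .
\end{equation}

\begin{lem}\label{lem:new}
Let $y>0$, and let $h$ be small in terms of a constant $C_0$. Suppose that on $[T-h\Delta,T]$,
\[
\|W\|_{C^2}+\alpha^2\Delta^2\|(v_1,v_2/\alpha)\|_{C^2}+\alpha\Delta\|\omega\|_{C^0}\le C_0,\qquad W_1\ge1/C_0,\qquad W_2'\ge1/C_0 .
\]
Suppose also that $W_2=0$ at $t=T$ and $y'=0$ at $t=T-h\Delta$. Put
\[
\tilde\alpha=\alpha h\,\frac{W_2'}{W_1}\Big|_{t=T},\qquad\tilde\Delta=h\Delta .
\]
For $\tilde\nu\in I$, normalize $y$ by $y(T)w_1(T)=\tilde G:=(\tilde\nu\tilde\alpha^2\tilde\Delta^2)^{-1}$. Then, for $v+yw$ and $\omega+|w|^2\partial_ty$, the left side of \eqref{eq:model} with parameters $\tilde\alpha,\tilde\Delta,\tilde\nu$ is at most $C(C_0)h$.
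\end{lem}

\begin{proof}
Let $\tilde\tau\in[0,1]$ be the new time variable. In $C^2$ with respect to $\tilde\tau$, equation \eqref{eq:ampW} and Taylor's formula give
\[
y=y(T)(1+O(h)),\qquad W_1=W_1(T)(1+O(h)),\qquad W_2=hW_2'(T)\big(\tilde\tau-1+O(h)\big).
\]
So $yw$, after rescaling, equals $(1,\tilde\tau-1)+O(h)$. The function $|w|^2\partial_ty$ is the primitive of $yw_2$ which vanishes at $\tilde\tau=0$. After rescaling it equals $\tilde\tau^2/2-\tilde\tau+O(h)$. Finally, $v_1$, $v_2$ and $\omega$ contribute $O(h^4)$, $O(h^3)$ and $O(h^2)$.
\end{proof}

Suppose that Proposition \ref{prop:layer} applies to these amplitudes. It then gives a continuous family of exact solutions indexed by $\tilde\nu$. Its errors add at most $e^{-N}$ to the left side of \eqref{eq:model}, because $\tilde\Delta\le1$ and $\tilde G\tilde\alpha\tilde\Delta\ge1$.

\subsection{Convergence to the toy model}

\begin{prop}\label{prop:step}
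Let $(X^\nu)$ be $\alpha$-ready, with $\alpha$ small. Then there are $\nu\in I$, a time $\tilde T\le T$ and a vector $\eta$ such that Proposition \ref{prop:layer}, applied to $X^\nu$ on $[0,\tilde T]$ with $N=\alpha^{-1/40}$, produces an $\tilde\alpha$-ready family. Its parameters satisfy
\[
C^{-1}\alpha^5\le\tilde\alpha\le C\alpha^5,\qquad\tilde\Delta=\alpha^4\Delta,\qquad\tilde t_0=\tilde T-\tilde\Delta\ge t_0+\Delta/2 .
\]
The new family satisfies \eqref{eq:model} with $\tilde\alpha^{1/2}/2$ on the right. Condition (G) holds with $t_-=t_0$, and $yw_1>0$ on $[t_0,\tilde T]$.
\end{prop}

\begin{proof}
\emph{Step 1: the direction.} For each $\nu$, choose $\eta$ so that $v\times w=1$ and $W_1=\alpha^{1/4}$ at $\tau=0$. Then $|w(t_0)|\le1$, so $|\eta|\le P^2$. The identities \eqref{eq:center} become
\[
V\times W=\nu,\qquad\varpi=V_1'W_1-V_1W_1'+\alpha^2(V_2'W_2-V_2W_2'),\qquad\varpi'=V_2 .
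\]
Eliminating $W_2$ gives a linear equation for $W_1$. By \eqref{eq:model}, its coefficients differ from those of $W_1'=A'$ by $O(\alpha^{1/2})$ in $C^1$. So, in $C^2[0,1]$,
\[
W_1=\alpha^{1/4}+A+O(\alpha^{1/2}),\qquad W_2=\nu-(\alpha^{1/4}+A)A''+O(\alpha^{1/2}).
\]
As $W_1\ge\alpha^{1/4}/2$, we also have $L=W_1+O(\alpha)$ in $C^2$. Hence \eqref{eq:V} gives
\begin{equation}\label{eq:Vscaled}
\Delta^2\V=\frac{LL''+W_2}{L^2}=\frac{\nu+O(\alpha^{1/2})}{L^2}>0 .
\end{equation}

\emph{Step 2: growth.} For $0\le\tau\le\alpha^{1/8}$ we have $L\le2\alpha^{1/4}$. So (G) holds on this interval with $\Gamma=\alpha^{-1/4}/(C\Delta)$, because $\alpha^{-1/8}/C\ge N^4$.

Take $y>0$ and let $q=z'/z$. By Lemma \ref{lem:ode}.3 and \eqref{eq:Vscaled}, $q\ge0$ for $\tau\ge C\alpha^{1/4}$. By compactness and the uniqueness in Lemma \ref{lem:toy}, $q-q_\nu\to0$ locally uniformly on $(0,1]$ as $\alpha\to0$. This convergence is uniform over all $\nu$ and all $\alpha$-ready families. Consequently
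\[
Q:=L^2y'/y=L^2q-LL'\quad\text{satisfies}\quad Q-Q_\nu\to0
\]
in the same sense.

\emph{Step 3: tuning.} For small $\alpha$, the function $W_2$ has a unique zero $\tau_1(\nu)$ near $\tau_\nu$. It depends continuously on $\nu$, and $W_1,W_2'\ge1/C$ near it. Let $h=\alpha^4$. The function $\nu\mapsto Q(\tau_1(\nu)-h)$ is continuous. By Step 2 and Lemma \ref{lem:toy}, it has opposite signs at $\nu_-$ and $\nu_+$. Fix a zero $\nu$, and put $\tilde T=t_0+\tau_1(\nu)\Delta$. The hypotheses of Lemma \ref{lem:new} now hold on $[\tilde T-h\Delta,\tilde T]$, with a fixed $C_0$.

\emph{Step 4: the new layer.} The amplitudes $y(\tilde T)$ in Lemma \ref{lem:new} are at most $\alpha^{-C}$, so (A) holds. For $\tau\ge\alpha^{1/2}$, the lower bound on $q$ from Lemma \ref{lem:ode} and \eqref{eq:ric} give $y'/y=q-L'/L=O(\alpha^{-1/2})$. Therefore
\[
\Pi=y\alpha\Delta^2\Big(W_1-2\alpha^2\frac{y'}y\,W\times W'\Big)>0 .
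\]
All earlier times lie before $\bar t$, and there $|\Pi|\le e^{-N^2}$ by \eqref{eq:tiny}. So (B) holds.

Apply Proposition \ref{prop:layer}. The new family satisfies \eqref{eq:model} with an error $C\alpha^4\le\tilde\alpha^{1/2}/2$. We have $\tilde\alpha^2\le\alpha^6\le\tilde\Delta$ and $\K\le1/10-\alpha+e^{-N}\le1/10-\tilde\alpha$. Finally, the norms $|\cdot|_{20}$ are at most $e^{N^4}$, while $\tilde N\ge N^5/C$.
\end{proof}

\subsection{The cascade}

Let $\F_0$ be an $\alpha_0$-ready family with $\alpha_0$ small. Iterating Proposition \ref{prop:step} gives $\alpha_n$-ready families $\F_n$ on $[0,T_n]$, with $T_n=t_n+\Delta_n$. It also gives members $X_n\in\F_n$, from which $\F_{n+1}$ is built. The intervals $[t_n,T_n]$ are nested and shrink to a time $T_*$. We call this sequence a \emph{cascade}, and we write $N_n=\alpha_n^{-1/40}$.

\begin{prop}\label{prop:cascade}
Every cascade has the following properties.
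\begin{enumerate}
\item For every $r$ and all large $n$, the members of $\F_n$ satisfy $|\cdot|_r\le e^{N_n/2}$.
\item For every $s$ there is $n(s)$ such that, for $n\ge n(s)$ and $Z\in\F_{n+1}$,
\[
\|Z-X_n\|_{C^1([0,t_n];H^s)}\le e^{-N_n}.
\]
One can take $n(s)=0$ if $|X_0|_{r(s)}\le e^{N_0}$ and $\alpha_0$ is below a threshold which depends only on $s$ and on the bounds for $\br'$.
\item The limit $X$ of the $X_n$ defines a solution of \eqref{eq:B} in $\X$ with lifespan $T_*$. It has properties 1--3 of Theorem \ref{thm:RT}, with $x(t)=X(t,0)$ and with $|x_*-X_0(T_*,0)|\le e^{-N_0}$ as the bound on the position.
\item As $k\to\infty$,
\[
\Delta_k\,\sup_{n>k}\ \sup_{Z\in\F_n}\|\nabla u_Z(t_k)\|_{L^\infty}\longrightarrow0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
1. We use induction on $r\ge20$; the case $r=20$ was shown in Step 4 above. Suppose the claim holds for $r-1$. For large $n$, Proposition \ref{prop:layer}.3 gives $|Z|_r\le e^{C_rN_n^3}|X_n|_r$ for all $Z\in\F_{n+1}$. Since $N_{n+1}\ge N_n^5/C$, the claim follows for $r$.

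2. The first assertion follows from statement 1 and Proposition \ref{prop:layer}.4, because $\bar t\ge t_n$. For the second, we may assume $r(s)\ge20$. By Proposition \ref{prop:layer}.3, the bound $|X_n|_{r(s)}\le e^{N_n}$ propagates from $n=0$ once $N_0$ is large in terms of $s$.

3. By statement 2, $X_n$ converges in $C^1([0,t];H^s)$ for every $t<T_*$ and every $s$. So $X$ satisfies \eqref{eq:cauchy} on $[0,T_*)$.

Let $G_n$ be the value of $G$ for $X_n$. On $[t_n,t_{n+1}]$, the layer added to $X_n$ has $yw_1>0$, and all later layers are negligible. So $-\partial_2\rho(t,x(t))=v_1\ge G_n/2$ there, for large $n$. Both $G_n$ and $G_n(t_{n+1}-t_n)\ge G_n\Delta_n/2$ tend to infinity. This proves the blow-up at $T_*$. By Proposition \ref{prop:layer}.2, $X_n$ converges uniformly on $[0,T_*]\times\R^2$, which gives the limit $x_*$ and its position.

The same statement shows that the Eulerian fields of $X_{n+1}$ and $X_n$ differ by at most $e^{CN_n-N_n^3/2}$ in $L^\infty$, and that their gradients are at most $e^{CN_n}$. By interpolation, the differences are summable in $C^\gamma$ for $\gamma<1$.

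By Proposition \ref{prop:layer}.4, $X_n$ converges in $C^1([0,T_*];H^s(|a|>a_0))$ for every $a_0>0$ and every $s$. Since $X$ is continuous at $(T_*,0)$, points outside a neighborhood of $x_*$ have labels away from $0$ at times close to $T_*$. This gives property 3.

4. We sum the gradient bound of Proposition \ref{prop:layer}.1 at time $t_k$. The layer which produces $X_j$, with $1\le j<k$, contributes at most $CG_j\alpha_j\Delta_j\le C/(\alpha_j\Delta_j)$, by Lemma \ref{lem:new}. The layer which produces $X_k$ has $\partial_ty(t_k)=0$. The later layers are negligible at time $t_k$, by \eqref{eq:tiny}. So the supremum is at most $C'+C/(\alpha_{k-1}\Delta_{k-1})$, where $C'$ does not depend on $k$. Now use $\Delta_k=\alpha_{k-1}^4\Delta_{k-1}$.
\end{proof}

\begin{rem}\label{rem:scaling}
The scaling $(u,\rho)\mapsto(\sigma u,\sigma^2\rho)(\sigma t,x)$ preserves \eqref{eq:B}, the number $\K$ and condition \eqref{eq:model}. The other conditions in Definition \ref{def:ready} hold with room to spare for large $n$. So the rescaled families are still $\alpha_n$-ready for large $n$, and they keep the properties above, with $e^{-N_n}$ and $e^{N_n/2}$ multiplied by constants.
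\end{rem}

\section{First layers and closing arguments}\label{sec:close}

\subsection{Proof of Theorem \ref{thm:RT}}\label{sub:RT}

After a translation and a scaling, we may assume $x^0=0$ and $\br'(0)=-1$. We may also assume $s\ge3$. Take the reference datum $(0,\br)$ and the solution $X=\id$. Its pressure Hessian is $\br'e_2\otimes e_2\le0$, so $\K=0$ on every time interval. At the center, $g=(0,-1)$ and $v=(1,0)$.

\begin{choice}
Let $c$ be a large constant, and let $N$ be large in terms of $c$, $s$ and $\varepsilon$. We add three layers, with directions and parameters
\[
\eta_1=(0,1),\quad\eta_2=(-c,1),\quad\eta_3=(c,1),\qquad N_{(1)}=N,\quad N_{(2)}=N^4,\quad N_{(3)}=N^{16}.
\]
We put $T^0=N^{65}$, $h=N^{-2600}$ and $\mathsf x(t)=\cosh t/\cosh T^0$.
\end{choice}

Below, $o(1)$ denotes a quantity which is arbitrarily small if first $c$ and then $N$ are large. Formulas for the vectors $w^{(j)}$ hold in $C^2$ up to errors $C(c)e^{-N}$, which come from Proposition \ref{prop:layer}.1. We use the slow time $\sigma=(t-T^0)/c$. For each layer, \eqref{eq:center} shows that $Q=|w|^2\partial_ty/(cy)$ solves
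\begin{equation}\label{eq:slow}
\frac{dQ}{d\sigma}=w_2-\frac{c^2Q^2}{|w|^2},\qquad Q|_{t=0}=0 .
\end{equation}
Two facts control this equation on the long interval. First, $\int\mathsf x\,d\sigma\le1/c$. Second, $Q=1$ is an exponentially attracting equilibrium of $dQ/d\sigma=1-Q^2$, whose basin contains $[0,\infty)$.

\emph{First layer.} Here $w^{(1)}=(0,1)$, and we take $y_1=\mathsf x/c$ on $[0,T^0]$. We have $\Pi=0$. This layer is weak, and it serves only to turn the other two near time $T^0$.

\emph{Second layer.} Now $w^{(2)}=(-c,1-\mathsf x)$. Let $\hat y$ be the solution of the amplitude equation with $\hat y(T^0)=1$. By \eqref{eq:slow}, $Q$ is bounded on $[0,T^0]$ and equals $1+o(1)$ on $[T^0/2,T^0]$. Hence, uniformly on $[0,T^0]$,
\[
\hat y=e^\sigma+o(1),\qquad\partial_t\hat y/\hat y=O(1/c).
\]
We take $y_2=-m\hat y/(2c)$, where $m$ ranges over a fixed interval chosen below. Since $w\times\partial_tw=O(c)$, we have $\Pi=|y_2|(c+O(1))>0$.

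\emph{Third layer.} Since $\eta_3\times\eta_2=2c$, we get
\[
w^{(3)}=(c,1+\mathsf x)+2cy_2\,w^{(2)}=\big(c(1+m\hat y),\ 1+\mathsf x-m\hat y(1-\mathsf x)\big).
\]
Let $Q_*$ be the solution of
\[
\frac{dQ_*}{d\sigma}=1-e^\sigma-\frac{Q_*^2}{(1+e^\sigma)^2},\qquad Q_*(-\infty)=1 .
\]
The product $Q_*\exp\int Q_*(1+e^\sigma)^{-2}d\sigma$ increases for $\sigma<0$, so $Q_*>0$ for $\sigma\le0$. Also $dQ_*/d\sigma\le1-e^\sigma$. So $Q_*$ has a first zero $\sigma_0>0$, and this zero is simple. Choose $1<m_-<m_+$ close to $e^{\sigma_0}$, with
\[
Q_*(\log m_-)>0>Q_*(\log m_+).
\]

Let $m\in[m_-,m_+]$. By \eqref{eq:slow}, the function $Q$ of the third layer is bounded on $[0,T^0]$, and it equals $Q_*(\sigma+\log m)+o(1)$ on $[T^0/2,T^0]$. For bounded $T^0-t$, we have in $C^1$
\[
w_2^{(3)}=1-m+(1+m)e^{t-T^0}+o(1).
\]
So $w_2^{(3)}$ has a zero $T(m)$ near $T^0-\log\frac{m+1}{m-1}$. It depends continuously on $m$, and the slope there is $m-1+o(1)>0$. The value of $Q$ at $t=T(m)-h$ is continuous in $m$ and equals $Q_*(\log m)+o(1)$. So it vanishes for some $m$. We fix this $m$ and put $T=T(m)$.

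Lemma \ref{lem:new} now applies with $\alpha=\Delta=1$ and with $C_0$ depending on $c$. It prescribes positive amplitudes $y_3$, with $y_3(T)$ of order $h^{-4}$, and an angle $\tilde\alpha$ of order $h$. Since $w_1^{(3)}\ge c/2$, $\partial_ty_3/y_3=O(1/c)$ and $w\times\partial_tw=O(c)$, we again have $\Pi>0$.

\emph{Conclusion.} Thus (B) holds for the three layers. On $[0,T^0/2]$, each $w^{(j)}$ is arbitrarily close in $C^2$ to the constant $\eta_j$ when $N$ is large. So $\V\ge1/(4c^2)$ there, and (G) holds because $T^0/(4c)\ge N_{(3)}^4$.

Fix $r=\max\{20,r(s)\}$. By Proposition \ref{prop:layer}.3, after the $j$-th layer we have $|\cdot|_r\le\exp(N_{(j)}^4)$. Also $\K\le3e^{-N}$. So (A) holds at each step, and Proposition \ref{prop:layer} applies three times.

We obtain an $\tilde\alpha$-ready family $\F_0$, for which $N_0=\tilde\alpha^{-1/40}$ is of order $N^{65}$. Its members satisfy $|\cdot|_r\le\exp(N^{64})\le e^{N_0}$. They lie within $3e^{-N}$ of $\id$, in $H^s$ at $t=0$ and in $L^\infty$ at all times.

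Apply Proposition \ref{prop:cascade}, with $n(s)=0$. The limit satisfies $\|X(0)-\id\|_{H^s}\le4e^{-N}$ and $|x_*|\le4e^{-N}$. Its initial velocity is zero, because $u_0=0$. Its initial buoyancy is $\br\circ\Phi$, with $\Phi=X(0)^{-1}$. Taking $N$ large proves the theorem.\hfill$\square$

\subsection{Small cascades}

\begin{lem}\label{lem:small}
Assume $\br'\le0$. For every $s$ and $\varepsilon$ there is a cascade, up to the scaling of Remark \ref{rem:scaling}, whose limit has an initial datum within $\varepsilon$ of $(0,\br)$ in $H^s$.
\end{lem}

\begin{proof}
If $\br$ is not constant, this was shown in Subsection \ref{sub:RT}. So let $\br=0$. Take a smooth compactly supported datum with $\nabla\rho_0(0)=-e_1$ and $\partial_1u_{0,2}(0)=1$. Let $X$ be its flow on $[0,h]$, with $h$ small. Then $\K=O(h)$.

Choose $\eta=e_1+O(h)$ with $g\cdot\eta=-1$ and $w_2(h)=0$. Then $w_1$ and $\partial_tw_2$ are close to $1$. A positive solution of the amplitude equation has $\partial_ty(0)=0$ and $\partial_ty/y=O(h)$, so $\Pi>0$. Apply Lemma \ref{lem:new} with $\alpha=\Delta=1$ and $T=h$, and Proposition \ref{prop:layer} with $N=h^{-1/200}$. This gives an $\tilde\alpha$-ready family with $\tilde\alpha$ of order $h$, since $N^4\le\tilde\alpha^{-1/40}$. It generates a cascade. The scaling of Remark \ref{rem:scaling}, with $\sigma$ small, makes the limiting datum small in $H^s$.
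\end{proof}

\subsection{Proof of Theorem \ref{thm:dense}}

We may assume $s\ge3$. If $(u_0,\rho_0)$ blows up,there is nothing to prove. So let $(u^b,\varrho^b)$ be its global solution, in the variables of \eqref{eq:pert}.

Let $x^j=(j,x_2^j)$, where $x_2^j$ is the midpoint of an interval of length $j$ on which $\br'\le1/j$. Put $\br_j=\br(\cdot+x_2^j)$. Along a subsequence, $\br_j'$ converges locally uniformly, with all its derivatives, to a function $\br_\infty'\le0$. By Lemma \ref{lem:small}, there is a cascade $(\F_n)$ over $\br_\infty$ whose limiting datum is within $\varepsilon/2$ of the equilibrium in $H^s$. We write $X_n^\nu$ for the members of $\F_n$ and $(u_n^\nu,\varrho_n^\nu)$ for their Eulerian fields. We will choose three large integers, first $k$, then $n>k$, and finally $j$.

\emph{Step 1: superposition.} Fix $n$, and consider
\[
(u^b,\varrho^b)(t,x+x^j)+(u_n^\nu,\varrho_n^\nu)(t,x),\qquad0\le t\le T_n .
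\]
As $j\to\infty$, this sum solves \eqref{eq:pert} for $\br_j$ up to an error which tends to $0$ in every $C^0H^r$, uniformly in $\nu$. Indeed, the error consists of products of the two summands and of the term $(\br_j'-\br_\infty')(u_n^\nu)_2$. Before translation, both summands range over compact subsets of each $H^r$, and $|x^j|\to\infty$.

By (S), the exact solution $\mathcal S^\nu$ with the same initial datum exists on $[0,T_n]$ for large $j$. It is continuous in $\nu$, and it differs from the sum by $o(1)$ in every $C^0H^r$. By \eqref{eq:pert}, the same holds for the time derivatives and for the non-hydrostatic pressure gradient. By Gr\"onwall's inequality, the displacement of its flow, started at any fixed time, differs by $o(1)$ in every $C^2H^r$ from the sum of the two displacements.

\emph{Step 2: the restart time.} The pressure Hessians of the members of $\F_n$ are bounded above by $1/(10T_*^2)$, since $\K\le1/10$ and $T_n\ge T_*$. So there is a constant $K$, independent of $n$ and $\nu$, such that for large $j$
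\[
\nabla^2p\le K,\qquad\|\nabla u(t)\|_{L^\infty}\le K+\|\nabla u_n^\nu(t)\|_{L^\infty}\qquad\text{for }\mathcal S^\nu\text{ on }[0,T_n].
\]
By Proposition \ref{prop:cascade}.4, we can fix $k$ such that, for all $n>k$ and all $\nu$,
\[
K\Delta_k^2\le\frac1{20},\qquad\Delta_k\big(K+\|\nabla u_n^\nu(t_k)\|_{L^\infty}\big)\le\frac1{20}.
\]
By Proposition \ref{prop:cascade}.2, $X_n^\nu$ converges in every $C^1([0,t_k];H^r)$ as $n\to\infty$, uniformly in $\nu$. Hence, for each $r$, the solutions $\mathcal S^\nu$ are bounded in $H^r$ on $[0,t_k]$ by a constant independent of $n$, $\nu$ and large $j$.

\emph{Step 3: a new cascade.} Take $t_k$ as the new initial time. Let $\hat X^\nu$ be the flow of $\mathcal S^\nu$ on $[t_k,T_n]$, with $\hat X^\nu(t_k)=\id$, reference datum $\mathcal S^\nu(t_k)$ and center $X_n^\nu(t_k,0)$. We check that this family is $\alpha_n$-ready over $\br_j$, for large $n$ and $j$.

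The interval has length at most $\Delta_k$, so $\K\le1/20$ by Step 2. Condition \eqref{eq:model} involves only $\nabla\rho$ and $\omega$ along the central trajectory, and $\F_n$ satisfies it with half the tolerance. So it persists for large $j$, by Step 1. The flow of $u_n^\nu$ from time $t_k$ is $X_n^\nu\circ X_n^\nu(t_k)^{-1}$. Thus Step 1 and Proposition \ref{prop:cascade}.1 give $|\hat X^\nu|_r\le C'e^{N_n/2}\le e^{N_n}$ for $r=\max\{20,r(s+1)\}$, with $C'$ independent of $n$. Continuity in $\nu$ was noted in Step 1.

The thresholds in Proposition \ref{prop:cascade} are uniform in $j$, because the $\br_j'$ obey the same bounds. We apply that proposition to the family $(\hat X^\nu)$. It gives a value of $\nu$ and a Lagrangian solution $\hat X$ which blows up in finite time and satisfies
\[
\|\hat X(t_k)-\id\|_{H^{s+1}}+\|\partial_t\hat X(t_k)-\partial_t\hat X^\nu(t_k)\|_{H^{s+1}}\le Ce^{-N_n}.
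\]
By the uniform bounds of Step 2, its Eulerian state at time $t_k$ belongs to $\X$ and differs from $\mathcal S^\nu(t_k)$ by at most $C'e^{-N_n}$ in $H^s$.

\emph{Step 4: back to time zero.} Apply (S) backward on $[0,t_k]$. Its constants do not depend on $n$, by Step 2. So, for large $n$, the blow-up solution extends to $t=0$, and its datum is within $C'e^{-N_n}$ of $\mathcal S^\nu(0)$ in $H^s$. Also $\mathcal S^\nu(0)$ differs from $(u^b,\varrho^b)(0,\cdot+x^j)$ by $(u_n^\nu,\varrho_n^\nu)(0)$, whose norm is less than $3\varepsilon/4$ for large $n$. Translating back by $x^j$, we obtain a datum in $\X$ which blows up and lies within $\varepsilon$ of $(u_0,\rho_0)$ in $H^s$.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, manuscript (2026), \url{https://cims.nyu.edu/~tristanb/boussinesq.pdf}.
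\bibitem{Br} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, J. Amer. Math. Soc. 2 (1989), 225--255.
\bibitem{CCN} S. Cao, Z. Chi and P. Nie, Density of forces producing Navier--Stokes blowup, arXiv:2609.10262.
\bibitem{CN} D. Chae and H.-S. Nam, Local existence and blow-up criterion for the Boussinesq equations, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997), 935--946.
\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I, II, arXiv:2210.07191 and arXiv:2305.05660.
\bibitem{CHX} Chen, Hou and Xiang, On finite-time blow-up of the 2D inviscid Boussinesq equations, preprint (2026), as cited in \cite{SWZ}.
\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force, arXiv:2505.20988.
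\bibitem{CM1} D. C\'ordoba and L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, arXiv:2309.08495.
\bibitem{CM2} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{Dai} M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.
\bibitem{EM} D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, Ann. of Math. 92 (1970), 102--163.
\bibitem{EP} T. M. Elgindi and F. Pasqualotto, From instability to singularity formation in incompressible fluids, arXiv:2310.19780.
\bibitem{HG} H. J. Hwang and Y. Guo, On the dynamical Rayleigh--Taylor instability, Arch. Ration. Mech. Anal. 167 (2003), 235--253.
\bibitem{MB} A. J. Majda and A. L. Bertozzi, Vorticity and Incompressible Flow, Cambridge University Press, 2002.
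\bibitem{OA} OpenAI, Finite time blowup for the Euler equation, manuscript (2026).
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.
\bibitem{Z1} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.
\bibitem{Z2} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
\end{thebibliography}

\end{document}
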